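\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage[center,big]{titlesec}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\uom}{\underline{\omega}}
\newcommand{\En}{\mathcal{E}}

\title{Approximating optimal transport in square-root depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $\delta$-additive approximation to a $k\times\ell$ optimal transport
problem with average cost $\bar C$ is computed, with high probability, in
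$\tO(\sqrt{\bar C/\delta})$ depth and $\tO(k\ell\sqrt{\bar C/\delta})$ work.
The best previous dimension-free depth with nearly linear work was linear in
$1/\delta$. The bounds follow from a $(1-\eps)$-approximation for weighted
bipartite $b$-matching with depth $\tO(1/\sqrt{\eps})$.
\end{abstract}

\section{Introduction}

Let $p\in\R_{\ge0}^\ell$ and $q\in\R_{\ge0}^k$ be probability distributions,
and let $C\in\R_{\ge0}^{k\times\ell}$ be a matrix of costs. The
\textbf{optimal transport problem} is to
\begin{equation}
 \text{minimize }\sum_{i,j}C_{ij}X_{ij}p_j
 \text{ over }X\in\R_{\ge0}^{k\times\ell}
 \text{ s.t. }Xp=q\text{ and }X^T\ones=\ones. \tag{T}
\end{equation}
A \textbf{$\delta$-additive approximation} is a feasible $X$ whose cost
exceeds the optimum by at most $\delta$. Running times depend on either the
maximum cost $\norm{C}_\infty$ or the \textbf{average cost}
$\bar C=\ip{q}{Cp}$, which can be much smaller. Setting every column of $X$
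to $q$ costs $\bar C$, so we assume $\delta\le\bar C$.

Following \citet{cuturi}, nearly linear time approximations were obtained by
\citet{awr} and \citet{dgk}. \citet{quanrud} reduced (T) to positive linear
programs. This gave sequential running times of
$\tO(k\ell(\bar C/\delta)^2)$ and $\tO(k\ell\norm{C}_\infty/\delta)$, the
latter found independently by \citet{bjks}. It also gave parallel algorithms
of depth $\tO((\bar C/\delta)^3)$ and $\tO((\norm{C}_\infty/\delta)^2)$, each
with work quadratic in the corresponding ratio.

The sequential problem has since been essentially settled by minimum cost
flow algorithms, which take $\tO(k\ell+(k+\ell)^{1.5})$ randomized time
\citep{bll} or $(k\ell)^{1+o(1)}$ deterministic time \citep{ckl,bck}. The
parallel problem has not. Among algorithms with nearly linear work and depth
polylogarithmic in the dimensions, the best dependence on $\delta$ is the
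following (stated in the original for $k=\ell$).

\begin{theorem}[\citet{jst}]\label{thm:jst}
There is a parallel algorithm for $\delta$-additive approximation of (T) with
$\tO(\norm{C}_\infty/\delta)$ depth and $\tO(k\ell\norm{C}_\infty/\delta)$
work.
\end{theorem}

Recently, \citet{dk} obtained $\tO(1/\eps)$ depth for all packing linear
programs. They also showed that this is nearly optimal for deterministic
algorithms that see a general packing program only through matrix-vector
products.

\subsection{Results}

We take the square root of the dependence on $1/\delta$, in both depth and
work, and replace the maximum cost by the average cost.

\begin{theorem}\label{thm:main}
With high probability, a $\delta$-additive approximation to (T) can be
computed with
\[
 \tO\Big(\sqrt{\bar C/\delta}\Big)\text{ depth}\qquad\text{and}\qquad
 \tO\Big(k\ell\sqrt{\bar C/\delta}\Big)\text{ total work}.
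\]
Here $\tO$ hides factors polylogarithmic in $k$, $\ell$ and
$\norm{C}_\infty/\delta$.
\end{theorem}

At the price of randomization, this one algorithm improves the dependence on
$\delta$ in all four bounds of the main theorem of \citep{quanrud}, and in
Theorem~\ref{thm:jst}. It follows from a result on sparse graphs. Let $(V,E)$
be a bipartite graph with sides $V_1,V_2$, with $m$ edges and no isolated
vertices. Let $A$ be its incidence matrix, so that
$(Ax)_v=\sum_{e\ni v}x_e$ is the \textbf{load} of $v$. The fractional
\textbf{$b$-matching problem} is to
\begin{equation}
 \text{maximize }\ip{w}{x}\text{ over }x\in\R_{\ge0}^E
 \text{ s.t. }Ax\le b. \tag{M}
\end{equation}

\begin{theorem}\label{thm:matching}
Suppose the entries of $w$ and $b$ lie in $[1,N]$, and $m,1/\eps\le N$. With
high probability, a feasible solution to (M) with at least $1-\eps$ times the
optimal weight can be computed with $\tO(1/\sqrt\eps)$ depth and
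$\tO(m/\sqrt\eps)$ work. Here $\tO$ hides factors polylogarithmic in $N$.
\end{theorem}

The square root arises as follows. Consider a sparse graph with bounded
costs, let $x^*$ be an optimal flow, and let $s^*$ be the slacks of an optimal
dual solution. Suppose we have a flow $f$ with error $\mu$ that is
\emph{central}, meaning that $x^*_e/f_e$ is small on average. Then we can
afford to smooth the dual constraint of each edge $e$ at a ``temperature''
proportional to $\mu/f_e$. The smoothed dual is smooth in the norm of the
Laplacian with conductances $f_e/\mu$. In this norm, a least squares fit is at
constant distance from the optimal dual solution, because
$\sum_ef_e(s^*_e)^2/\mu=O(\ip{f}{s^*}/\mu)=O(1)$. Accelerated gradient
descent therefore halves the error in about $\mu^{-1/2}$ steps, each a
Laplacian solve. A logarithmic barrier keeps the next flow central.

Two things go wrong in general. In a dense graph the useful edges may carry
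very little flow. We cap the load of the gradient at each vertex, and use
expanders to show that $f$ still controls the curvature. With unbalanced
costs, the dual variables have very different ranges. We first compute an
upper bound for each one separately.

\subsection{Additional background}

The smoothing and acceleration framework is due to \citet{nesterov}.
Accelerating in an electrical norm and then draining the excess flow is an
idea of \citet{lrs}, who used it for undirected flows. The closest precedent
for the square root is the work of \citet{kls}, following \citet{madry}. For
unit-capacity flow they reach additive error $m^{1/3+o(1)}$ in $m^{1/3+o(1)}$
interior point steps, each of which calls an $\ell_p$-norm flow solver.
Reweighting a barrier to handle dense graphs goes back to \citet{ls}, and
halving an edge set by expander decomposition goes back to \citet{st}. Our
price computation combines scaling \citep{bertsekas,gt}, proportional
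allocation \citep{azm} and damped matrix scaling \citep{cpsv}.

Minimum cost flow solves (T) with $\tO(\sqrt{k+\ell})$ depth and
$\tO(k\ell+(k+\ell)^{1.5})$ work \citep{bgjv}. Theorem~\ref{thm:main} has
smaller depth when $\bar C/\delta\ll k+\ell$, but it can use more work. We do
not know whether its depth is possible with $\tO(k\ell)$ work, or
deterministically, and we prove no lower bound. With unit data and
$\eps<1/|V|$, Theorem~\ref{thm:matching} finds the size of a maximum matching
with $\tO(\sqrt{|V|})$ depth and $\tO(m\sqrt{|V|})$ work, as in \citep{ls}.
Any exponent smaller than $1/2$ would improve both of those bounds.

\subsection{Organization}

The proof is a chain of reductions. Section~\ref{sec:matching} reduces (T) to
(M). Section~\ref{sec:prices} reduces (M) to instances with known bounds on
the dual solution. Section~\ref{sec:frames} reduces these to a centering
step, which is implemented in Section~\ref{sec:centering}.

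We work in the PRAM model with unit-cost real arithmetic, including $\exp$ and
$\log$. We assume that $N$ exceeds a large constant, and freely replace $N$ by
a fixed power of itself. We call a computation \textbf{cheap} if it takes
$\tO(m)$ work and $\tO(1)$ depth. For $d\in\R^V$ and an edge $e=uv$ we write
$d_e=d_u+d_v$. For real $s$ we write $s^\pm=\max\{\pm s,0\}$.

\section{Reduction to matching}\label{sec:matching}

We identify $X$ with the \textbf{plan} $x_{ij}=X_{ij}p_j$, which has row sums
$q$ and column sums $p$. (Columns of $X$ with $p_j=0$ can be set to $q$.) A
\textbf{subplan} is a nonnegative matrix with row sums at most $q$ and column
sums at most $p$. Define weights
\[
 w_{ij}=(Cp)_i+(C^Tq)_j-C_{ij}.
\]
The roundings in \citep{awr,quanrud} send the leftover supply to the leftover
demand. We instead spread each of them over the whole opposite side.

\begin{lemma}\label{lem:complete}
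A subplan $x$ can be converted, with $O(k\ell)$ work and logarithmic depth,
into a plan of cost at most $2\bar C-\ip{w}{x}$. Every plan $x$ has cost
exactly $2\bar C-\ip{w}{x}$.
\end{lemma}
\begin{proof}
Let $q'=q-x\ones$ and $p'=p-x^T\ones$, and let $\alpha$ be their common total
mass. Then
\[
 2\bar C-\ip{w}{x}=\ip{C}{x}+\ip{q'}{Cp}+\ip{q}{Cp'},
\]
which proves the second claim. The right side is the cost of
$x+q'p^T+q(p')^T$. This matrix has row sums $(1+\alpha)q$ and column sums
$(1+\alpha)p$. Dividing by $1+\alpha$ gives a plan and does not increase the
cost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:matching}]
By Lemma~\ref{lem:complete}, the maximum weight of a subplan is $2\bar C$
minus the optimum of (T). Delete the edges of weight less than $\delta/4$, and
the vertices of mass less than $\delta/(8(k+\ell)\norm{C}_\infty)$. Since
$w_{ij}\le2\norm{C}_\infty$, the maximum weight drops by at most $\delta/2$.
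After rescaling, what remains is an instance of (M) with $N$ polynomial in
$k$, $\ell$ and $\norm{C}_\infty/\delta$. Solving it with
$\eps=\delta/(4\bar C)$ loses at most another $\delta/2$. Now apply
Lemma~\ref{lem:complete}.
\end{proof}

\section{Reduction to bounded potentials}\label{sec:prices}

Consider the following problem on a bipartite graph, with costs of either
sign:
\begin{equation}
 \text{minimize }\ip{c}{x}\text{ over }x\in\R_{\ge0}^E
 \text{ s.t. }Ax=b. \tag{B}
\end{equation}
Its dual is to maximize $\ip{b}{y}$ over \textbf{potentials} $y\in\R^V$ whose
\textbf{slacks} $s(y)=c-A^Ty$ are nonnegative. For $\omega\in\R_{>0}^V$, let
$\norm{d}_\omega=\sum_v\omega_v|d_v|$. The next theorem is proved in
Sections~\ref{sec:frames} and~\ref{sec:centering}.

\begin{theorem}\label{thm:core}
Suppose (B) is feasible, and we are given $\omega$ such that some optimal dual
solution has $|y^*_v|\le\omega_v$ for all $v$. Suppose the entries of $b$ and
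$\omega$ lie in $[1/N,N]$, and $1\le m,1/\eps\le N$. With high probability,
with $\tO(1/\sqrt\eps)$ depth and $\tO(m/\sqrt\eps)$ work, one can compute
$x\ge0$ such that $Ax\le64b$, $\norm{Ax-b}_\omega\le\eps\ip{b}{\omega}$, and
$\ip{c}{x}$ exceeds the optimum by at most $\eps\ip{b}{\omega}$.
\end{theorem}

To apply this to (M), whose optimum we denote by $\OPT\ge1$, we need bounds
$\omega$ with $\ip{b}{\omega}=\tO(\OPT)$. We get them by making one side
artificially scarce.

Given \textbf{prices} $a\in\R_{\ge0}^{V_1}$, each $j\in V_2$ has the following
options: an edge $ij$, with surplus $w_{ij}-a_i$, or opting out, with surplus
$0$. An \textbf{$\eta$-equilibrium} $(a,x)$ distributes exactly $b_j$ units
from each $j\in V_2$ among options whose surplus is within $\eta$ of the best
at $j$.

\begin{lemma}\label{lem:compare}
Let $(a,x)$ and $(a',x')$ be $\eta$-equilibria, and let $\lambda>0$,
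$\gamma\in(0,1]$ and $t_0\ge0$. Suppose $x$ loads every $i\in V_1$ by at most
$\lambda b_i$, and $x'$ loads every $i$ with $a'_i-a_i>t_0$ by at least
$(1+\gamma)\lambda b_i$. Then $a'_i-a_i\le t_0+O(\eta\log(N)/\gamma)$ for all
$i$.
\end{lemma}
\begin{proof}
Let $U_t=\{i:a'_i-a_i>t\}$, and take $t\ge t_0+2\eta$. Suppose $j$ uses
$i\in U_t$ in $x'$ and uses option $i'$ in $x$. Treat opting out as an option
of weight and price $0$. Adding the two equilibrium conditions gives
\[
 a'_{i'}-a_{i'}\ge a'_i-a_i-2\eta>t-2\eta\ge0.
\]
Thus $x$ sends all of $b_j$ into $U_{t-2\eta}$. Summing over such $j$ gives
$(1+\gamma)b(U_t)\le b(U_{t-2\eta})$. Every nonempty set $U$ has
$1\le b(U)\le N^2$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:prices}
One can cheaply compute an $N^{-2}$-equilibrium $(a,x)$ that loads every
$i\in V_1$ by at most $b_i/128$ and has $\sum_ib_ia_i=\tO(\OPT)$.
\end{lemma}
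\begin{proof}
With $a=0$ and everyone opting out, we have an $N$-equilibrium. We halve
$\eta$ a total of $O(\log N)$ times, keeping all loads at most $\lambda b_i$.
Let $\gamma=1/\log N$. Each halving will multiply $\lambda$ by $e^{O(\gamma)}$
and add $\tO(\OPT)$ to $\sum_ib_ia_i$. Starting with a small enough constant
$\lambda$ then proves the lemma.

Suppose $(a,x)$ is a $2\eta$-equilibrium, and let $\theta=\eta/(20\log N)$.
Ignore the edges of weight less than $\eta/2$. For $d\in\R_{\ge0}^{V_1}$, let
each $j$ divide $b_j$ among its remaining options in proportion to
$\exp(\text{surplus}/\theta)$ under the prices $a+d$. Let $\load_i(d)$ be the
resulting load. For a parameter $P=\Theta(\log^4N)$, consider the map
\[
 d_i\ \mapsto\ \frac{P}{P+1}
 \Big(d_i+\theta\log\frac{\load_i(d)}{\lambda b_i}\Big)^+.
\]
The expression in parentheses depends on $d$ only through the normalizing sums
at the vertices $j$, so it is $1$-Lipschitz in $\ell_\infty$. The map is
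therefore a contraction with ratio $P/(P+1)$. At its fixed point $d$,
\[
 \load_i(d)\le\lambda b_i\exp(d_i/(P\theta)),
 \quad\text{with equality if }d_i>0.
\]

At each $j$, move the mass of every option that is more than $\eta/2$ below
the best remaining option onto that best option. This moves $O(N^{-8})$ mass
in total. An ignored edge beats opting out by less than $\eta/2$, so the
result is an $\eta$-equilibrium. Apply Lemma~\ref{lem:compare} with precision
$2\eta$ and $t_0=2\gamma P\theta$. If the constant in $P$ is large enough,
then
\[
 d_i\le2\gamma P\theta+O(\eta\log(N)/\gamma)\le3\gamma P\theta=\tO(\eta).
\]
The new loads are therefore at most $e^{4\gamma}\lambda b_i$. In particular,
the flow is feasible for (M). It uses only edges of weight at least $\eta/2$,
so its total mass is at most $2\OPT/\eta$. Every $i$ with $d_i>0$ has load
$\Omega(b_i)$. Hence $\sum_ib_id_i=\tO(\OPT)$.

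Finally, $O(P\log N)$ iterations of the map find $d$ to within $\theta N^{-4}$.
This error changes the loads by a factor $1+O(N^{-4})$ and changes
$\sum_ib_id_i$ by at most $1$.
\end{proof}

Apply Lemma~\ref{lem:prices} twice, exchanging the sides, to get a price $a_v$
for every $v\in V$. Let $\omega_v=a_v+\Theta(N^{-2}\log N)$, with a large
enough constant. Then $\ip{b}{\omega}=\tO(\OPT)$.

\begin{lemma}\label{lem:overflow}
Every optimal dual solution $a^*\in\R_{\ge0}^V$ of (M) has $a^*\le\omega$.
Moreover, given $x\ge0$ with $Ax\le64b$, one can cheaply compute a feasible
solution to (M) of weight at least
$(1-1/N)\ip{w}{x}-O(\norm{(Ax-b)^+}_\omega)$.
\end{lemma}
\begin{proof}
By complementary slackness, an optimal solution and the prices $a^*$ on $V_1$
form a $0$-equilibrium in which every $i$ with $a^*_i>0$ has load $b_i$.
Lemma~\ref{lem:compare}, with $\lambda=1/2$, $\gamma=1$ and $t_0=0$, gives
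$a^*\le\omega$ on $V_1$. The other side is symmetric.

For the second claim, let $o_i=(Ax-b)_i^+$ for $i\in V_1$, and let
$\rho=\max_io_i/b_i$. Scale down the edges at each $i$ to remove $o_i$ units.
Each $j\in V_2$ loses at most $64\rho b_j$ units. Redistribute these units in
the proportions that $j$ uses in the equilibrium of Lemma~\ref{lem:prices}.
The loads on $V_2$ do not increase. The new overflow $o'$ is at most the mass
added at each vertex, so $o'_i\le\rho b_i/2$ and $\norm{o'}_1\le\norm{o}_1$.

Let $\beta_j$ be the best surplus at $j$. A unit removed from $ij$ has weight
at most $a_i+\beta_j$. A unit added to option $i'$ has weight at least
$a_{i'}+\beta_j-N^{-2}$. So the weight drops by at most
$\ip{a}{o}-\ip{a}{o'}+N^{-2}\norm{o}_1$. After $O(\log N)$ rounds we have
$\rho\le1/N$, and the total drop telescopes to $O(\sum_i\omega_io_i)$, where
$o$ is the initial overflow. Treat $V_2$ in the same way, and then divide by
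$1+1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching} from Theorem~\ref{thm:core}]
Assume $N\ge2/\eps$. Add a dummy vertex to each side, with capacity equal to
the total original capacity of the other side. Join it by edges of weight $0$
to every vertex of the other side, including the other dummy. With $c=-w$ this
is a feasible instance of (B), with optimum $-\OPT$. An optimal dual solution
is $-a^*$, extended by $0$ on the dummies. Give the dummies
$\omega_v=N^{-2}$, so that still $\ip{b}{\omega}=\tO(\OPT)$. Apply
Theorem~\ref{thm:core} with accuracy $\eps/\operatorname{polylog}N$, discard
the dummy edges, and apply Lemma~\ref{lem:overflow}.
\end{proof}

\section{Reduction to centering}\label{sec:frames}

We turn to Theorem~\ref{thm:core}. We use two parallel algorithms as black
boxes, and they are our only source of randomness.\footnote{There are
$\operatorname{polylog}N$ calls in all. We pad each input to at least
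$m+\log N$ vertices, so that all calls succeed with high probability. For
Lemma~\ref{lem:solver} we add pendant vertices. For Lemma~\ref{lem:expander}
we take disjoint copies and keep the copy with the fewest cut edges.}

\begin{lemma}[\citet{sz}, following \citet{ps}]\label{lem:solver}
Let $\mathcal L$ be the Laplacian of a connected weighted graph with $O(m)$
edges. With high probability, one can cheaply construct a symmetric linear
operator $Z$ with $\frac13\mathcal L^+\preceq Z\preceq3\mathcal L^+$ that can
be applied cheaply.
\end{lemma}

\begin{lemma}[\citet{cmps}]\label{lem:expander}
There is $\phi=1/\operatorname{polylog}N$ with the following property. Given a
graph with at most $m$ edges, with high probability one can cheaply partition
its vertices into clusters, each inducing a subgraph of conductance at least
$\phi$, with at most a quarter of the edges between clusters.
\end{lemma}

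Round $\omega$ up to powers of two, and scale $b$ so that $\ip{b}{\omega}=1$.
Fix an optimal flow $x^*$, and let $s^*=s(y^*)$. The \textbf{head} of an edge
is its endpoint of larger $\omega$, with ties going to $V_1$. The other
endpoint is its \textbf{tail}. Let $\uom_e$ be the value of $\omega$ at the
tail, and recall that $\omega_e$ is the sum over both endpoints. A
\textbf{bundle} consists of all the edges with a given head and a given value
of $\uom_e$.

Delete every edge with $c_e>\omega_e$, and every edge whose cost exceeds the
minimum in its bundle by more than $2\uom_e$. These edges have $s^*_e>0$, so
$x^*$ does not use them. Afterwards,
\begin{equation}\label{eq:ranges}
 |c_e|\le\omega_e,\qquad 0\le s^*_e\le2\omega_e,\qquad
 |s^*_e-s^*_{e'}|\le4\uom_e\ \text{ for $e,e'$ in one bundle.}
\end{equation}
For the analysis, define the convex function
\[
 \err(x)=\ip{x}{s^*}+\norm{Ax-b}_\omega.
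\]
We have $\ip{c}{x}-\ip{c}{x^*}=\ip{x}{s^*}+\ip{y^*}{Ax-b}\le\err(x)$. So it
suffices to find $x\ge0$ with $Ax\le64b$ and $\err(x)\le\eps/2$.

A flow $f\ge0$ and a number $\mu>0$ define a norm on potentials as follows.
For $t\in\R^E$, let $\bar t_e$ be the $f$-weighted mean of $t$ over the bundle
of $e$, or $0$ if the bundle has no flow. Define $\En$ and a positive definite
matrix $H$ by
\[
 \En(t)=\frac1\mu\sum_ef_e\Big(\frac{(t_e-\bar t_e)^2}{\uom_e}
 +\frac{\bar t_e^{\,2}}{\omega_e}\Big),\qquad
 \norm{d}_H^2=\En(A^Td)+\sum_v\frac{b_vd_v^2}{\omega_v}.
\]
Give each bundle $B$ an extra variable $d_B$. Minimizing a quadratic in one
variable for each bundle shows that
\begin{equation}\label{eq:network}
 \En(A^Td)=\min_{(d_B)}\ \sum_B\ \sum_{e=uv\in B}\frac{f_e}{\mu}
 \Big(\frac{(d_v+d_B)^2}{\omega_v}+\frac{(d_u-d_B)^2}{\omega_u}\Big),
\end{equation}
where $u$ is the head. Now negate the variables of $V_2$ and of the bundles
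with heads in $V_2$. Then \eqref{eq:network} shows that $H$ is a Schur
complement of a grounded Laplacian with $O(m)$ edges, in which each $v$ is
joined to the ground with conductance $b_v/\omega_v$. So
Lemma~\ref{lem:solver} gives an operator $Z$ with
$\frac13H^{-1}\preceq Z\preceq3H^{-1}$. By Richardson iteration, we can also
cheaply solve systems in $H$ to relative error $N^{-O(1)}$.

The algorithm maintains the following object. Here
$K=\operatorname{polylog}N$ is fixed in the proof of Lemma~\ref{lem:halve}. A
\textbf{$\mu$-frame} is a flow $f\ge0$ together with \textbf{temperatures}
$\sigma\in\R^E$ such that
\begin{itemize}
\item[(F1)] $\err(f)\le\mu$ and $Af\le64b$;
\item[(F2)] $\mu\omega_e/4\le\sigma_e\le\omega_e$ for all $e$, and
 $\ip{x^*}{\sigma}\le\mu$;
\item[(F3)] $\sum_eM_ed_e^2/\sigma_e\le K\norm{d}_H^2$ for all $d\in\R^V$ and
 all $M\in\R_{\ge0}^E$ with $AM\le b$.
\end{itemize}
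We always have $\eps/2\le\mu\le1$ when we work from a $\mu$-frame. The next
lemma is proved in Section~\ref{sec:centering}.

\begin{lemma}[Centering]\label{lem:center}
Given a $\mu$-frame and a nonempty set $S\subseteq E$, with
$\tO(\sqrt{K/\mu})$ depth and $\tO(m\sqrt{K/\mu})$ work one can compute
$f'\ge0$, positive on $S$, such that
\[
 \err(f')\le\mu/2,\qquad Af'\le64b,\qquad
 \sum_{e\in S}\frac{x^*_e}{f'_e}\le O(\log N)\,|S|.
\]
The constant in the last bound does not depend on $K$.
\end{lemma}

\begin{lemma}\label{lem:halve}
For a suitable $K=\operatorname{polylog}N$, a $\mu$-frame can be converted to
a $(\mu/2)$-frame by $O(\log N)$ calls to Lemma~\ref{lem:center} and cheap
additional computation.
\end{lemma}
\begin{proof}
We settle the new temperatures $\sigma'$ in rounds, starting from $S_1=E$. In
round $j$, apply Lemma~\ref{lem:center} to the given frame and the set $S_j$
of unsettled edges. Call the output $f^j$. For $e\in S_j$, propose the
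temperature
\[
 \sigma^j_e=\min\Big\{\omega_e,\ \max\Big\{\frac{\mu\omega_e}{8},\
 \frac{\zeta\mu}{|S_j|f^j_e}\Big\}\Big\},
\]
where $\zeta=\Theta(1/\log^2N)$ has a small enough constant. Settle the edges
with $\sigma^j_e=\omega_e$ at once. Split the others into at most
$P=O(\log^3N)$ parts, according to the value of $\omega$ on each side and the
value of $\lfloor\log_2\sigma^j_e\rfloor$. Apply Lemma~\ref{lem:expander} to
each part. Call a vertex $v$ of a cluster $U$ \emph{good} if
\[
 \deg_U(v)\ge|S_j|\,b_v\omega_v/(4P).
\]
Settle every edge inside a cluster that has two good endpoints. An edge
settled in round $j$ gets $\sigma'_e=\sigma^j_e$.

At most $|S_j|/4$ edges run between clusters. Since $\ip{b}{\omega}=1$, at
most $|S_j|/4$ edges inside clusters have an endpoint that is not good. Thus
$|S_{j+1}|\le|S_j|/2$, and there are $J=O(\log N)$ rounds. Let $f'$ be the
average of $f^1,\dots,f^J$. Let $\mu'=\mu/2$, and let $H'$ be the matrix
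defined by $f'$ and $\mu'$.

Property (F1) holds by convexity. For (F2), the range of $\sigma'_e$ is clear.
Since $\sum_ex^*_e\omega_e=1$, Lemma~\ref{lem:center} gives
$\ip{x^*}{\sigma'}\le\mu/8+J\zeta\mu\cdot O(\log N)\le\mu'$.

For (F3), fix $M$ and $d$. By Cauchy--Schwarz,
\begin{equation}\label{eq:diag}
 \sum_e\frac{M_ed_e^2}{\omega_e}\le\sum_v\frac{b_vd_v^2}{\omega_v},
\end{equation}
which handles the edges settled at once. Next consider a cluster $U$ of round
$j$. Its tails $v$ have a common value $\omega_v=\Omega$, its heads $u$ have a
common value $\omega_u=\Omega'\ge\Omega$, and its proposed temperatures lie in
some interval $[\tau,2\tau)$. The edges of $U$ at a head $u$ lie in one
bundle. Let $d'_u$ be the minimizing value of that bundle's variable in
\eqref{eq:network}, for the flow $f'$. Put
\[
 \Gamma_U=\sum_{uv\in E(U)}\Big(\frac{(d_v+d'_u)^2}{\Omega}
 +\frac{(d_u-d'_u)^2}{\Omega'}\Big).
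\]
Apply Cheeger's inequality to the function equal to $d_v$ on tails and $-d'_u$
on heads. It gives a number $h$ with
\[
 \sum_v\deg_U(v)(d_v-h)^2+\sum_u\deg_U(u)(d'_u+h)^2
 \le\frac{2\Omega}{\phi^2}\Gamma_U.
\]
Using $(d_u+h)^2\le2(d_u-d'_u)^2+2(d'_u+h)^2$ and $\Omega'\ge\Omega$, we get
\[
 \sum_v\frac{\deg_U(v)}{\omega_v}(d_v-h)^2
 +\sum_u\frac{\deg_U(u)}{\omega_u}(d_u+h)^2\le\frac{6}{\phi^2}\Gamma_U.
\]
Now $d_e^2\le2(d_v-h)^2+2(d_u+h)^2$, and $AM\le b$, and settled edges have
good endpoints. Therefore
\[
 \sum_{e\text{ settled in }U}\frac{M_ed_e^2}{\sigma'_e}
 \le\frac2\tau\cdot\frac{4P}{|S_j|}\cdot\frac{6}{\phi^2}\Gamma_U.
\]
Every edge of $U$ has $f'_e\ge f^j_e/J\ge\zeta\mu'/(J\tau|S_j|)$. So the right
side is at most $48PJ/(\zeta\phi^2)$ times the contribution of $E(U)$ to
\eqref{eq:network}, taken with $f'$ and $\mu'$. Each edge lies in at most one
cluster per round. Summing over clusters proves (F3) for $H'$, with
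$K=1+48PJ^2/(\zeta\phi^2)$. This value does not depend on the value of $K$ in
the given frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By \eqref{eq:diag}, the flow $f=0$ with temperatures $\sigma_e=\omega_e$ is a
$1$-frame. Apply Lemma~\ref{lem:halve} until $\mu\le\eps/2$, and output the
flow.
\end{proof}

\section{Centering by accelerated descent}\label{sec:centering}

It remains to prove Lemma~\ref{lem:center}. Fix a $\mu$-frame $(f,\sigma)$,
its matrix $H$, and a nonempty set $S\subseteq E$. We first show that the norm
given by $H$ provides a good starting point, and that a residual that is small
in the dual norm can be rerouted.

\begin{lemma}\label{lem:start}
One can cheaply compute $y_0$ with $\norm{y_0-y^*}_H\le4$.
\end{lemma}
\begin{proof}
The quadratic $\Theta(y)=\En(s(y))+\sum_vb_vy_v^2/\omega_v$ is nonnegative and
has Hessian $2H$. By \eqref{eq:ranges} and (F1),
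\[
 \En(s^*)\le\frac1\mu\sum_ef_e\big(4|s^*_e-\bar s^*_e|+2\bar s^*_e\big)
 \le\frac{10}{\mu}\ip{f}{s^*}\le10.
\]
So $\Theta(y^*)\le11$, and the minimizer of $\Theta$ is within $\sqrt{11}$ of
$y^*$ in the $H$-norm. As $\Theta(0)\le N^{O(1)}$, one solve in $H$ finds the
minimizer to within $1/2$.
\end{proof}

\begin{lemma}\label{lem:reroute}
Given $\bar x\ge0$ with
$\ip{\bar x}{s^*}+\norm{b-A\bar x}_{H^{-1}}\le\mu/64$, one can cheaply compute
$f'$ with $\frac{15}{16}\bar x\le f'\le\bar x+f/8$ and $\err(f')\le\mu/2$.
\end{lemma}
\begin{proof}
The entries of $H$ are at most $N^{O(1)}$. So an accurate solve gives $d$ with
$\norm{d}_H\le\mu/32$ and $\norm{b-A\bar x-Hd}_\omega\le\mu/32$. Let
$t=A^Td$, and put
\[
 \alpha_e=\frac{t_e-\bar t_e}{\mu\uom_e},\qquad
 \beta_e=\frac{\bar t_e}{\mu\omega_e}.
\]
With products and quotients taken coordinatewise,
$Hd=A(f(\alpha+\beta))+bd/\omega$. By Cauchy--Schwarz and
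$\ip{b}{\omega}=1$, we have $\norm{bd/\omega}_\omega\le\norm{d}_H\le\mu/32$.
Also,
\[
 \sum_ef_e(\uom_e\alpha_e^2+\omega_e\beta_e^2)=\En(t)/\mu\le\mu/1024.
\]

Clip $\alpha$ and $\beta$ to $[-1/48,1/48]$. Clipping moves a number $\xi$ by
at most $12\xi^2$. Then subtract from the clipped $\alpha$ its $f$-weighted
mean on each bundle. Call the results $\hat\alpha$ and $\hat\beta$, and let
$h=f(\hat\alpha+\hat\beta)$. Then $|h_e|\le f_e/16$.

Both $\alpha$ and $\hat\alpha$ have mean zero on each bundle. Hence
$\sum f_e|\hat\alpha_e-\alpha_e|\le24\sum f_e\alpha_e^2$ on each bundle, and
the flow $f(\hat\alpha-\alpha)$ changes only the loads of the tails. It
follows that
\[
 \norm{A(h-f(\alpha+\beta))}_\omega
 \le\sum_ef_e(24\uom_e\alpha_e^2+12\omega_e\beta_e^2)\le\mu/32.
\]
Altogether, $\norm{A(\bar x+h)-b}_\omega\le3\mu/32$. Let
$f'=\frac{15}{16}(\bar x+h)+\frac1{16}f$. The coordinatewise bounds follow
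from $|h|\le f/16$, and
\[
 \err(f')\le\ip{\bar x}{s^*}+\tfrac1{16}\ip{f}{s^*}+\tfrac{3}{32}\mu
 +\tfrac1{16}\err(f)\le\mu/2. \qedhere
\]
\end{proof}

We now smooth the dual. Let $r=\lceil c_0\log_2N\rceil$ for a large absolute
constant $c_0$. Put
\[
 \Delta=\frac{\mu}{128},\quad \nu=\frac{\Delta}{3r},\quad
 \pi_v=\frac{\nu\deg_S(v)}{|S|\,b_v},\quad
 \tau_e=\frac{\nu}{\mu}\sigma_e+\pi_e,\quad
 \kappa_{uv}=2\min\{b_u,b_v\}.
\]
By (F2), we have $\ip{x^*}{\tau}\le\nu+\ip{b}{\pi}=3\nu$ and
$\tau_e\ge2^{-r}$. For $s\in\R^E$ and $z\in\R_{\ge0}^V$, define
\begin{align*}
 G(s,z)&=\sum_e\kappa_e\frac{(s_e^-)^{r+1}}{(\tau_e+z_e)^r}
 +4\sum_vb_vz_v^{1+1/r},\\
 \Psi(s)&=\min_{z\ge0}G(s,z)
 -\frac{\nu}{|S|}\sum_{e\in S}\int_0^{s_e}\frac{d\xi}{\tau_e+\xi^+}.
\end{align*}
The first term of $\Psi$ penalizes negative slacks. In it, $z_v$ raises the
temperature around $v$ just enough to cap the load of the gradient there. The
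second term is a logarithmic barrier on $S$, continued linearly to negative
slacks.

The function $G$ is jointly convex, because $\xi^{r+1}/t^r$ is the perspective
of $\xi^{r+1}$. So $\Psi$ is convex, and $\Psi(0)=0$. If $z$ is the minimizer
for $s$, then $G(\cdot,z)$ is a smooth upper bound on the first term of $\Psi$
that touches it at $s$. Hence $\Psi$ is differentiable, and
$x(s)=-\nabla\Psi(s)$ is the nonnegative flow
\begin{equation}\label{eq:gradient}
 x_e(s)=(r+1)\kappa_e\rho_e^r+\frac{\nu\,\ones[e\in S]}{|S|(\tau_e+s_e^+)},
 \qquad\text{where }\rho_e=\frac{s_e^-}{\tau_e+z_e}.
\end{equation}
Let $Y=\{y:\norm{y}_\infty\le2^{r-3}\}$. For $y\in Y$ we have
$\norm{s(y)}_\infty\le2^{r-1}$.

\begin{lemma}\label{lem:smooth}
The function $y\mapsto\Psi(s(y))$ is $L$-smooth on $Y$ in the $H$-norm, for
some $L=\Theta(r^2K)$. Moreover, for $y\in Y$ and $s=s(y)$:
\begin{enumerate}
\item $Ax(s)\le23b$;
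\item $\Psi(s)\ge2\ip{x^*}{s^-}-\Delta$;
\item $x(s)$ can be cheaply computed to $\ell_1$-error $2^{-4r}$, with the
 first term of \eqref{eq:gradient} nonnegative and the second term exact.
\end{enumerate}
\end{lemma}
\begin{proof}
The derivative of $G$ in $z_v$ is
\begin{equation}\label{eq:dz}
 4(1+1/r)\,b_vz_v^{1/r}-r\sum_{e\ni v}\kappa_e\rho_e^{r+1}.
\end{equation}
It is strictly increasing in $z_v$ and is nonpositive at $z_v=0$. It is
positive at $z_v=2^r$, since there $\rho_e\le1/2$. So, for any values of the
other coordinates, it has a unique root in $[0,2^r]$, which we call the
\emph{best response} of $v$.

\emph{Loads.} At the minimizer, \eqref{eq:dz} vanishes, and so
$\sum_{e\ni v}\kappa_e\rho_e^{r+1}\le9b_v/r$. Separating the cases
$\rho\le1/2$ and $\rho>1/2$ gives $\rho^r\le2\rho^{r+1}+2^{-r}$ and
$\rho^{r-1}\le4\rho^{r+1}+2^{1-r}$. The first inequality shows that the first
term of \eqref{eq:gradient} loads $v$ by at most $22b_v$. The second term
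loads $v$ by at most $b_v$, because $\tau_e\ge\pi_v$ for $e\ni v$. This proves
(1).

\emph{Smoothness.} Let
\[
 M_e=r(r+1)\kappa_e\rho_e^{r-1}+\frac{\nu\,\ones[e\in S]}{|S|\tau_e}.
\]
The same estimates give $AM\le O(r)b$. Replace the minimum in $\Psi$ by its
touching upper bound $G(\cdot,z)$. This shows that the upper symmetric second
derivative of $\Psi(s(\cdot))$ at $y$, in direction $d$, is at most
\[
 \sum_e\frac{M_ed_e^2}{\tau_e}\le\frac\mu\nu\sum_e\frac{M_ed_e^2}{\sigma_e}
 \le O(r^2K)\norm{d}_H^2,
\]
by (F3). This holds at every point of $Y$, which gives smoothness.

\emph{Lower bound.} We have $\kappa_e\ge2x^*_e$. Also
$\xi^{r+1}/t^r\ge\xi-t$ for $\xi\ge0$ and $t>0$, and
$4z_v^{1+1/r}\ge2z_v-2^{1-r}$. Since $Ax^*=b$, the terms linear in $z$ cancel,
and
\[
 G(s,z)\ge2\ip{x^*}{s^-}-2\ip{x^*}{\tau}-2^{1-r}\norm{b}_1
 \ge2\ip{x^*}{s^-}-7\nu.
\]
The barrier is at least $-\nu\log(1+4^r)$. These losses total at most
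$3r\nu=\Delta$, which proves (2).

\emph{Computation.} Let $\gamma=1/(r^2+r+1)$. We claim that updating all
vertices to their best responses is a contraction in $\ell_\infty$ with ratio
$1-\gamma$. Suppose $\norm{z-z'}_\infty=D>0$. Let $\xi$ be the best response
of $v$ to $z$, and let $\xi'=\xi+(1-\gamma)D$. For $e=uv$, the denominators
$t_e=\tau_e+z_u+\xi$ and $t'_e=\tau_e+z'_u+\xi'$ satisfy $t_e\le t'_e+\gamma D$
and $t'_e\ge\xi'$. So, in passing from $(z,\xi)$ to $(z',\xi')$, the sum in
\eqref{eq:dz} grows by a factor of at most $\exp((r+1)\gamma D/\xi')$. On the
other hand,
\[
 (\xi')^{1/r}\ge\xi^{1/r}\exp\Big(\frac{(1-\gamma)D}{r\xi'}\Big)
 =\xi^{1/r}\exp\Big(\frac{(r+1)\gamma D}{\xi'}\Big).
\]
Hence \eqref{eq:dz} is nonnegative at $(z',\xi')$, and the best response to
$z'$ is at most $\xi'$. The claim follows by symmetry.

The fixed point of this contraction is the minimizer. So $O(r^3)$ rounds, each
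with $O(r)$ steps of bisection, find it to any accuracy $2^{-O(r)}$. As
$\tau_e\ge2^{-r}$, this proves (3).
\end{proof}

\begin{lemma}\label{lem:descent}
With $\tO(\sqrt{K/\mu})$ depth and $\tO(m\sqrt{K/\mu})$ work, one can compute
$\bar x\ge0$, positive on $S$, such that
\[
 A\bar x\le24b,\qquad
 \ip{\bar x}{s^*}+\norm{b-A\bar x}_{H^{-1}}\le\frac{\mu}{64},\qquad
 \sum_{e\in S}\frac{x^*_e}{\bar x_e}\le18r|S|.
\]
\end{lemma}
\begin{proof}
Let $F(y)=\ip{c}{x^*}+\Delta-\ip{b}{y}+\Psi(s(y))$. Its gradient is
$Ax(s(y))-b$. Since $\ip{c}{x^*}-\ip{b}{y}=\ip{x^*}{s(y)}$,
Lemma~\ref{lem:smooth} gives
\begin{equation}\label{eq:lower}
 F(y)\ge\sum_ex^*_e|s_e(y)|\ge0\qquad\text{for }y\in Y.
\end{equation}
With $s=s(y)$ and $x=x(s)$, convexity gives $\Psi(s)+\ip{x}{s}\le\Psi(0)=0$.
So for every $d\in\R^V$,
\begin{equation}\label{eq:tangent}
 F(y)+\ip{\nabla F(y)}{y^*+d-y}\le\Delta-\ip{x}{s^*}-\ip{b-Ax}{d}.
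\end{equation}

Let $Q=3LZ^{-1}$, so that $LH\preceq Q\preceq9LH$. Write $\norm{\cdot}$ for
the $Q$-norm and $\norm{\cdot}_*$ for its dual. Let $a_t=t/4$ and
$W_t=a_1+\dots+a_t$, and note that $a_t^2\le W_t/2$. Start from
$\hat y_0=\tilde y_0=y_0$, given by Lemma~\ref{lem:start}. For
$t=1,\dots,T$, set
\begin{align*}
 y_t&=(W_{t-1}\hat y_{t-1}+a_t\tilde y_{t-1})/W_t,&
 x_t&=x(s(y_t)),\qquad g_t=Ax_t-b,\\
 \hat y_t&=y_t-Q^{-1}g_t,&
 \tilde y_t&=\tilde y_{t-1}-a_tQ^{-1}g_t.
\end{align*}
The output is $\bar x=\sum_ta_tx_t/W_T$. We will take
$T=\tO(\sqrt{K/\mu})\le N$. Each step is cheap, and $A\bar x\le24b$.

All iterates lie in $Y$, by induction. Indeed, $H\succeq N^{-2}I$, and
$|g_t|\le24b$ coordinatewise as long as $y_t\in Y$. So $y_0$ and every step
have $\ell_\infty$-norm $N^{O(1)}$, with an exponent independent of $c_0$.

For now, suppose the $x_t$ are exact. Let $y=y^*+d$ with $\norm{d}_H\le1$.
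Smoothness, convexity and the update of $\tilde y_t$ give, respectively,
\begin{align*}
 F(\hat y_t)&\le F(y_t)-\tfrac12\norm{g_t}_*^2,\\
 W_tF(y_t)&\le W_{t-1}F(\hat y_{t-1})
 +a_t\big(F(y_t)+\ip{g_t}{\tilde y_{t-1}-y_t}\big),\\
 a_t\ip{g_t}{\tilde y_{t-1}-y}
 &=\tfrac12\norm{\tilde y_{t-1}-y}^2-\tfrac12\norm{\tilde y_t-y}^2
 +\tfrac12a_t^2\norm{g_t}_*^2.
\end{align*}
Combine these with \eqref{eq:tangent} and sum over the first $t$ steps. Since
$\norm{y_0-y}^2=O(L)$, we obtain
\begin{equation}\label{eq:master}
 W_t\Big(F(\hat y_t)+\tfrac14\norm{g_t}_*^2\Big)
 +\sum_{j\le t}a_j\big(\ip{x_j}{s^*}+\ip{b-Ax_j}{d}\big)\le W_t\Delta+O(L).
\end{equation}
With the approximate $x_t$ of Lemma~\ref{lem:smooth}, the error in $x_t$ is
only ever paired with vectors of $\ell_\infty$-norm $O(2^r)$. It adds
$O(T^32^{-3r})$ to the right side, so \eqref{eq:master} remains true.

First take $t=T$, use \eqref{eq:lower}, and maximize over $d$. This gives
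\[
 \ip{\bar x}{s^*}+\norm{b-A\bar x}_{H^{-1}}\le\Delta+O(L/T^2).
\]
Next take $d=0$. By convexity,
$F(y_t)\le F(\hat y_t)+\norm{g_t}_*^2+O(2^{-3r})$. So \eqref{eq:lower} and
\eqref{eq:master} give $F(y_t)\le4\Delta+O(L/W_t)$, and hence
\[
 \frac1{W_T}\sum_ta_tF(y_t)\le4\Delta+O(L\log(T)/T^2).
\]
Choose $T=\tO(\sqrt{L/\Delta})$ so that both error terms are at most $\Delta$.
As $2\Delta=\mu/64$, this proves the second claim of the lemma.

Finally, let $u_e=\sum_ta_ts_e(y_t)^+/W_T$. By \eqref{eq:lower},
$\sum_ex^*_eu_e\le5\Delta$. By \eqref{eq:gradient} and Jensen's inequality,
$\bar x_e\ge\nu/(|S|(\tau_e+u_e))$ for $e\in S$. Therefore
\[
 \sum_{e\in S}\frac{x^*_e}{\bar x_e}\le\frac{|S|}{\nu}(3\nu+5\Delta)
 \le18r|S|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
Apply Lemma~\ref{lem:reroute} to the output of Lemma~\ref{lem:descent}. Then
$\err(f')\le\mu/2$ and $Af'\le24b+Af/8\le64b$. Since
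$f'\ge\frac{15}{16}\bar x$, we also have
$\sum_{e\in S}x^*_e/f'_e\le20r|S|$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:core}, \ref{thm:matching}
and~\ref{thm:main}.

\end{document}
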